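# Subdiffusion from unitary dynamics in the tilted Fermi-Hubbard model on the Bethe lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Density waves in a tilted Fermi-Hubbard gas have been observed to relax in a time $\tau\propto\lambda^4$, and this has been explained by postulating hydrodynamic equations for particles and heat. We derive the law from the Hamiltonian on the Bethe lattice of large but finite coordination number. The system is isolated, has no disorder, and may have an interaction comparable to its bandwidth. We prove that the memory kernel of the currents decays exponentially and that the Onsager matrix is strictly positive. It follows that, for every nonzero tilt in an explicit range, a long density wave decays exponentially at a rate proportional to $\lambda^{-4}$. We also obtain the crossover to diffusion: the integrated relaxation time is the sum of a $\lambda^2$ term and a $\lambda^4$ term, with a relative error that is uniformly small in the tilt. The proof rests on an inequality for the growth of operators on a tree.

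*Introduction.*—Guardado-Sanchez *et al.* [1] found that tilting a two-dimensional Fermi-Hubbard system changes the relaxation of density waves from $\tau\propto\lambda^2$ to $\tau\propto\lambda^4$. Building on Ref. [2], they traced this to energy conservation: a particle current releases tilt energy, which must diffuse away as heat. Their model assumes local equilibrium and contains three unknown transport coefficients.

The exponent has since been understood as a case of fracton hydrodynamics [3,4]. Zhang obtained it from a strong-tilt expansion and from a large-$N$ saddle point of coupled SYK sites [5]. The crossover has been studied in the mass-imbalanced Hubbard model [6] and in Stark chains [7,8]. Closest to our work are Ref. [7], which proves that the dipole moment is asymptotically conserved at infinite temperature, and Ref. [8], which writes the subdiffusion coefficient as a memory function and evaluates it numerically. Neither fixes the exponent rigorously. That requires showing that a Green-Kubo integral of an isolated interacting system converges and does not vanish.

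Here we show both for the Hamiltonian of Ref. [1] on the Bethe lattice. To our knowledge this is the first proof of the $\lambda^4$ law for a time-independent quantum Hamiltonian. The square lattice is not covered.

We use Mori's projection [9], positive commutators [10] and spectral deformation [11]. The last two were applied to Liouvillians of systems coupled to free reservoirs in Ref. [12]. Operator size as a measure of irreversibility comes from Ref. [13], and operator growth on trees was studied in Ref. [14]. Defining relaxation rates by discarding large operators goes back to Ref. [15]. The new ingredient is a notion of size for which the Hubbard Liouvillian has a positive commutator.

*System.*—Let $q$ be even. The sites $v$ form the Cayley tree of the free group on $q/2$ generators, which is the universal cover of $\mathbb Z^{q/2}$. The coordinate $x_v$ counts signed steps along the first generator. Each site has one neighbor at $x_v+1$, one at $x_v-1$, and $q-2$ at $x_v$. For $q=4$ this is the square lattice with its plaquettes opened. The Hamiltonian is

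$$
H=-t_h\sum_{\langle vw\rangle,\sigma}(c^\dagger_{v\sigma}c_{w\sigma}+\text{h.c.})+U\sum_v(n_{v\uparrow}-\rho)(n_{v\downarrow}-\rho)-F\sum_v x_vn_v ,
\tag{1}
$$

with $t_h>0$ and filling $\bar n=2\rho\in(0,2)$. Averages are taken in the infinite-temperature state at this filling. With $s=\sqrt{\rho(1-\rho)}$, the variances per site of the density and of the nontilt energy are

$$
\chi_n=2s^2,\qquad \chi_e=2qt_h^2s^2+U^2s^4 .
$$

A weak density wave of wave number $k=2\pi/\lambda$ has relative amplitude

$$
C(k,t)=\chi_n^{-1}\sum_v e^{-ikx_v}\langle (n_v-\bar n)(n_o(t)-\bar n)\rangle ,
$$

where $o$ is the origin. Its integrated relaxation time is $\tau(k)=\lim_{z\downarrow0}\int_0^\infty e^{-zt}C(k,t)\,dt$.

*Results.*—Define the coupling $g=Us/(t_h\sqrt q)$. We assume

$$
0<g\le1,\qquad |1-\bar n|\,U\le c_0\,t_h\sqrt q,\qquad |F|\le Us/8,
\tag{2}
$$

where $c_0>0$ is an absolute constant. At half filling the second condition is empty, and $U$ may reach about half the bandwidth. Every filling is allowed at smaller $g$. For large $q$ the tilt may greatly exceed $t_h$.

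**Theorem.** *Assume (2) and $q\ge q_0(g)$. There are diffusivities $D_n(F)$ and $D_{\rm th}(F)$, bounded above and below by positive constants independent of $F$, with the following properties as $k\to0$.*

*(i) Uniformly in $F$, including $F=0$,*

$$
\tau(k)=\left[\frac1{D_nk^2}+\frac{\chi_nF^2}{\chi_eD_{\rm th}k^4}\right](1+O(k)).
\tag{3}
$$

*(ii) For fixed $F\ne0$ there is $\gamma_F>0$ such that, uniformly in $t\ge0$,*

$$
C(k,t)=(1+O(k^2))\,e^{-\Gamma t}+O(k^2e^{-\gamma_Ft}),
$$

$$
\Gamma=\frac{D_{\rm th}k^4}{F^2}\left[qt_h^2+U^2\frac{\bar n}4\Big(1-\frac{\bar n}2\Big)\right](1+O(k)).
\tag{4}
$$

All couplings and $q$ are held fixed in these limits. Equation (4) is the decay rate proposed in Ref. [1], with $q$ in place of $4$.

The logarithmic slope of the bracket in Eq. (3) is

$$
\alpha=2+\frac{2}{1+\chi_eD_{\rm th}k^2/(\chi_nD_nF^2)} .
$$

Reference [1] found a formula of this shape for the slowest decay rate by assuming that two ratios of transport coefficients are small. Equation (3) needs no such assumption.

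*Hydrodynamic model.*—We now obtain the hydrodynamic equations as an exact reduction of the dynamics. For a particle-conserving local operator $A$ of zero mean, put $A_k=\sum_ve^{ikx_v}A_v$. Define the inner product

$$
\langle A_k,A'_k\rangle=\sum_ve^{-ikx_v}\langle A_v^\dagger A'_o\rangle .
$$

The Liouvillian $L=i[H,\cdot\,]$ is skew-adjoint. It is translation invariant, because a translation changes $H$ only by a multiple of the particle number.

Let $n$ and $e$ be the Fourier components of the density and of the nontilt energy, with bond terms placed at bond midpoints. With $\kappa=2\sin(k/2)$,

$$
Ln=i\kappa j,\qquad Le=Fj+i\kappa J .
\tag{5}
$$

Here $j$ is the particle current along $x$, and the second equation defines the energy current $J$. Neither current depends on $F$. At $k=0$ we have $J=\sum(x_{h'}-x_h)\,i[h,h']$, summed over unordered pairs of local nontilt terms.

In the occupation basis the densities are real and the currents imaginary, so the currents are orthogonal to the densities. Let $P$ project on the span of $n$ and $e$, and let $Q=1-P$. Then $PLP=0$. In the basis $n/\sqrt{\chi_n}$, $e/\sqrt{\chi_e}$, the Schur complement formula gives

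$$
P(z-L)^{-1}P=(z+\Sigma)^{-1},\qquad \Sigma=E^\dagger ME,\qquad
E=\begin{pmatrix}i\kappa/\sqrt{\chi_n}&F/\sqrt{\chi_e}\\0&i\kappa/\sqrt{\chi_e}\end{pmatrix},
\tag{6}
$$

where

$$
M_{ab}(z,k)=\int_0^\infty e^{-zt}\langle J_a,e^{tQLQ}J_b\rangle\,dt,\qquad (J_1,J_2)=(j,J).
$$

Replacing $M(z,k)$ by a constant gives the three-coefficient model of Ref. [1]. The next statement, proved in the Supplement, justifies that replacement.

**Proposition.** *Under the hypotheses of the theorem there are $\gamma,k_0>0$, independent of $F$, such that for $|k|\le k_0$:*

*(a) The integrand of $M$ decays exponentially. For ${\rm Re}\,z>-\gamma$, $M$ is analytic and bounded, and $M(z,k)=M(z,0)+O(k)$. These bounds are uniform in $z$ and $F$.*

*(b) The Onsager matrix $M^0=M(0,0)$ is positive definite, uniformly in $F$.*

*(c) If $F\neq0$, then $z+F^2M_{11}(z,0)/\chi_e$ has no zero with ${\rm Re}\,z\ge0$.*

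Time reversal makes $M^0$ real and symmetric. We set

$$
D_n=\frac{\det M^0}{\chi_nM^0_{22}},\qquad D_{\rm th}=\frac{\det M^0}{\chi_eM^0_{11}} .
$$

To prove (i), note that Eq. (6) gives $\tau=(\Sigma(0,k)^{-1})_{11}=y\,M(0,k)^{-1}y^\dagger$. Here $y=(\sqrt{\chi_n}/i\kappa)\,(1,\,iF/\kappa)$ is the first row of $E^{-1}$. By (a) and (b), replacing $M(0,k)$ by $M^0$ costs a relative error $O(k)$, uniformly in $F$. The cross terms then cancel because $M^0$ is real and symmetric. This is Eq. (3).

To prove (ii), write the Laplace transform of $C$ as $1/(z+\sigma)$, where

$$
\sigma=\Sigma_{11}-\frac{\Sigma_{12}\Sigma_{21}}{z+\Sigma_{22}}=\frac{z\Sigma_{11}+\det\Sigma}{z+\Sigma_{22}} .
$$

By (a) and (c), for small $k$ the denominator stays away from zero in some half-plane ${\rm Re}\,z\ge-\gamma_F$. Hence $\sigma=O(k^2)$ there. By Rouché's theorem, $1/(z+\sigma)$ has exactly one pole $-\Gamma$ in this half-plane. It satisfies $\Gamma=O(k^2)$ and has residue $1+O(k^2)$. On the boundary line, $1/(z+\sigma)-1/z=O(k^2/|z|^2)$, so shifting the inversion contour gives the stated form of $C$.

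The equation for the pole can be written $\Gamma=\det\Sigma/({\rm tr}\,\Sigma-\Gamma)$. We have

$$
\det\Sigma=\frac{\kappa^4\det M}{\chi_n\chi_e},\qquad {\rm tr}\,\Sigma=\frac{F^2M^0_{11}}{\chi_e}+O(k).
$$

Thus $\Gamma=D_{\rm th}(\chi_e/\chi_n)k^4F^{-2}(1+O(k))$, which is Eq. (4). ∎

At this pole the $21$ and $11$ entries of Eq. (6) have the ratio $-\Sigma_{21}/(\Sigma_{22}-\Gamma)$. To leading order the slow mode therefore obeys $e=-(\chi_e/\chi_nF)\,\partial_xn$. This is the quarter-wavelength shift between temperature and density measured in Ref. [1].

*Summary and outlook.*—On a Bethe lattice of large finite degree, the $\lambda^4$ law, its crossover to diffusion and the locked temperature profile all follow from the tilted Fermi-Hubbard Hamiltonian, with no assumption of thermalization. The thermal diffusivity is given by convergent correlation integrals and is strictly positive.

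The result concerns linear response. We have not evaluated $q_0$ or $D_{\rm th}$ numerically, and we do not treat tilts beyond the range (2). The proof uses the fact that on a tree an operator can grow outward from nearly every site it occupies. This fails inside a large operator on the square lattice, where the problem remains open.

## Supplemental material

We use units $t_h\sqrt q=1$ and write $w=|1-\bar n|U$ and ${\rm Re}\,K=(K+K^\dagger)/2$. Unless stated otherwise, $C$ denotes an absolute constant.

### Operator space

Give each site four modes $i=(\sigma,\pm)$, standing for $c^\dagger_{v\sigma}/\sqrt s$ and $c_{v\sigma}/\sqrt s$. Wick-ordered, particle-conserving monomials in these modes are orthonormal. We identify them with occupation states of auxiliary fermions $a_{vi}$, which we call *quanta*. Let $N_v$ count the quanta at $v$, let $N=\sum_vN_v$, and let $\pi_r$ project a site on occupation $r$.

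The space $\mathcal H_k$ is spanned by the spin-singlet vectors $A_k$. Translations act freely on finite nonempty configurations, so the norm is the $\ell^2$ norm over translation orbits. On this space $N$ is even and at least $2$. An inequality between local terms, summed over all translates, holds on $\mathcal H_k$.

By Wick's theorem, left multiplication by a term of $H$ is the normal-ordered substitution

$$
c^\dagger\to\sqrt s\,a_+^\dagger+\rho\,a_-/\sqrt s,\qquad c\to\sqrt s\,a_-^\dagger+(1-\rho)\,a_+/\sqrt s .
$$

For right multiplication, the coefficients $\rho$ and $1-\rho$ become $-(1-\rho)$ and $-\rho$. Subtracting gives

$$
L=L_h+g(B-B^\dagger)+L_2+L_F .
$$

The four parts act as follows.

- $L_h$ moves a quantum $i$ to a neighboring site with amplitude $\eta_iq^{-1/2}$, where $\eta_{(\sigma,\pm)}=\mp i$.
- $B=\sum_{v,i}\beta^\dagger_{vi}a_{vi}$. Up to a phase, $\beta^\dagger_{vi}$ creates the three modes at $v$ other than the conjugate $\bar\imath$ of $i$. On one site, $B$ maps occupation $1$ isometrically onto occupation $3$ and annihilates all other occupations.
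- $L_2$ is a sum of on-site terms of norm at most $Cw$. Each preserves $N_v$ and vanishes for $N_v\le1$.
- $L_F$ multiplies a monomial by $-iF$ times its dipole moment.

We call $K$ *$N$-bounded by $b$* if $|\langle\phi,K\psi\rangle|\le b\|N^{1/2}\phi\|\|N^{1/2}\psi\|$. Suppose $K=\sum_XK_X$ is translation invariant, and $K_X$ vanishes unless the set $X$ is occupied both before and after it acts. Cauchy-Schwarz then shows that $K$ is $N$-bounded by $\sum_{X\ni o}\|K_X\|$.

Each application of $L$ raises $N$ by at most $2$ and changes the dipole moment by at most $1$. Local vectors are therefore analytic vectors, and by Nelson's theorem they form a core for $L$. The infinite-volume Heisenberg dynamics exists by the Lieb-Robinson bound. Its generator agrees with $L$ on this core, so it equals $e^{tL}$.

### Operator growth

Let $Z_{vw}$ project on configurations with no quanta in the branch at $v$ that contains its neighbor $w$. Let $d_v$ be the number of nonempty branches at $v$. The *hull* of a configuration is the smallest subtree containing its occupied sites. If $V$ is a set of hull sites that contains all occupied ones, then

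$$
\sum_{v\in V}d_v\le2|V| ,
\tag{S1}
$$

because the remaining hull sites have degree at least $2$.

A *leaf* is a site with $N_v=d_v=1$, and its *parent* is its neighbor in the hull. Let $\ell_v$ count the leaves with parent $v$. Let $N'$ count the quanta that are not on leaves.

The hops that enlarge the hull are

$$
S=\sum_vS_v,\qquad S_v=\sum_if^\dagger_{vi}a_{vi},\qquad f^\dagger_{vi}=q^{-1/2}\eta_i\sum_{w\sim v}a^\dagger_{wi}Z_{vw}.
$$

Then $L_h=S-S^\dagger+L_{\rm in}$, where $L_{\rm in}$ contains the hops that leave the hull unchanged. With $R=S+gB$,

$$
L=R-R^\dagger+L_{\rm in}+L_2+L_F .
\tag{S2}
$$

Define the *grade* of a configuration as the number of hull edges plus $N/2$. The operator $R$ raises the grade by one, and the last three terms of (S2) preserve it.

At $k=0$, grade 1 is spanned by $n$, and $e$ has grade 2. Both vectors are conserved when $F=0$. Separating grades shows that $R$ and $R^\dagger$ annihilate them. Since $R$ does not depend on $F$, it commutes with $P$ at $k=0$ for every tilt.

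Although $Z_{vw}$ is nonlocal, it commutes with every term of $L$ and $R$ except hops across the edge $vw$. Indeed, other hops conserve the number of quanta in the branch, and on-site terms never fill an empty site or empty an occupied one. Consequently, terms on disjoint edges or sites commute.

### Positive commutator

**Lemma.** *If $c_0$ is small enough and $q\ge q_0(g)$, then at $k=0$*

$$
{\rm Re}\,[R^\dagger,L]\ge g^2N/30\quad\text{on the range of }Q .
$$

We first compute $[R^\dagger,R]$, which preserves the grade.

Consider the terms of $S$ on directed edges $v\to w$ and $v'\to w'$ with $v\ne v'$. If the edges are disjoint, $S^\dagger_{v\to w}$ and $S_{v'\to w'}$ commute. Otherwise $w=v'$, or $w'=v$, or both, or $w=w'$. In each case both products vanish, because the first move violates the occupancy condition of the second. The only exception is a lone pair of quanta on one site, which has grade 1. So $[S^\dagger,S]=\sum_v[S_v^\dagger,S_v]$ on the range of $Q$.

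From the definitions,

$$
\{f_{vi},f^\dagger_{vi'}\}=\delta_{ii'}\Big(1-\frac{d_v}q\Big)+\frac{\bar\eta_i\eta_{i'}}q\sum_{w\sim v}a^\dagger_{wi'}Z_{vw}a_{wi}.
$$

Hence $\|f_{vi}\|\le1$. Cauchy-Schwarz also gives $\sum_if_{vi}^\dagger f_{vi}\le\ell_v$. Since $a_{vi}$ anticommutes with $f_{vi'}$ and $f^\dagger_{vi'}$,

$$
[S_v^\dagger,S_v]=\sum_{i,i'}a^\dagger_{vi}\{f_{vi},f^\dagger_{vi'}\}a_{vi'}-\sum_if^\dagger_{vi}f_{vi}\ \ge\ N_v-\ell_v-\frac{Cd_vN_v}q .
$$

By (S1), the last term sums to at most $CN/q$.

Next, $[B^\dagger,B]=\sum_v(\pi_1-\pi_3)_v$. The operator $f_{vi}$ commutes with $B$, because it removes a branch holding exactly one quantum, and $B$ cannot produce such a branch. Therefore $[S^\dagger,B]=-\sum_{v,i}\beta^\dagger_{vi}f_{vi}$.

Each leaf contributes $1+g^2$ through $N_v+g^2\pi_1$, and we assign this contribution to its parent. Let $N'_v$ and $\pi_1'$ denote $N_v$ and $\pi_1$ restricted to non-leaves. We obtain

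$$
[R^\dagger,R]\ge\sum_v\Big[N'_v+g^2(\pi'_1-\pi_3)_v+g^2\ell_v-gT_v\Big]-\frac{CN}q,
\tag{S3}
$$

where $T_v=\sum_i(\beta^\dagger_{vi}f_{vi}+\text{h.c.})$.

*Grade at least 3.* Here a parent is never itself a leaf. The operator $\beta^\dagger_{vi}$ acts only on an empty site or on a site holding just the mode $\bar\imath$. Dropping the index $v$, and writing $n_{\bar\imath}$ for the occupation of that mode, we have

$$
\sum_i\|\pi_0f_i\psi\|^2\le\langle\ell\rangle,\qquad \sum_i\|\pi_0\beta_i\psi\|^2=\langle\pi_3\rangle,
$$

$$
\sum_i\|n_{\bar\imath}\pi_1f_i\psi\|^2\le\langle\pi_1'\rangle,\qquad \sum_i\|\pi_1\beta_i\psi\|^2=4\langle\pi_4\rangle .
$$

Apply $2gxy\le\delta x^2+g^2y^2/\delta$ with $\delta=2g^2/3$ to the first pair and with $\delta=g^2+\frac12$ to the second. For $g\le1$ this gives

$$
gT_v\le\tfrac23g^2\ell_v+\tfrac32\pi_3+(g^2+\tfrac12)\pi_1'+\tfrac83\pi_4 .
$$

In the bracket of (S3), a non-leaf with $1,2,3,4$ quanta then retains at least $\frac12,2,\frac12,\frac43$ respectively. Each leaf retains $g^2/3$. Hence

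$$
[R^\dagger,R]\ge\tfrac1{12}(N'+g^2N)-CN/q .
\tag{S4}
$$

*Grade 2.* This sector consists of bond states, which have two adjacent leaves, and of states with four quanta on one site. On bond states $T_v$ has zero expectation, so (S3) gives $[R^\dagger,R]\ge2g^2-C/q\ge g^2$.

Let $\psi\perp e$ have a four-quantum part of norm $r$. Write $\psi=\psi_b+\mu e$, with $\psi_b$ a bond state. The four-quantum part of $e$ carries a fraction $g^2/(2+g^2)$ of its squared norm. Therefore

$$
\|\psi_b\|^2=\|\psi\|^2+|\mu|^2\|e\|^2\ge\|\psi\|^2+2r^2/g^2 .
$$

Since $[R^\dagger,R]e=0$,

$$
\langle\psi,[R^\dagger,R]\psi\rangle\ge g^2\|\psi\|^2+2r^2\ge\tfrac14\langle N'+g^2N\rangle .
$$

Thus (S4) holds on the whole range of $Q$. It remains to bound the commutators of $R^\dagger$ with the last three terms of (S2).

*Tilt.* Only hops along $x$ fail to commute with $L_F$, and each site has two such edges. So $[R^\dagger,L_F]$ is $N$-bounded by $C|F|q^{-1/2}$.

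*Inner hops.* Let $X_b$ project on configurations in which the edge $b$ lies in the hull and has an occupied endpoint. Let $X_b'$ also allow that endpoint to be the parent of a leaf. By (S1), $\sum_bX_b\le\sum_bX'_b\le4N$. The term $L_b$ of $L_{\rm in}$ on $b$ satisfies $L_b=X_bL_bX_b$ and $\|L_b\|\le Cq^{-1/2}$. In particular, $L_{\rm in}$ is $N$-bounded by $Cq^{-1/2}$.

Let $R_b$ collect the terms of $R$ that touch $b$. Then $\|R_b\|\le C$, because $\|S_v\|\le4$ and hops into a site from different neighbors have orthogonal domains and orthogonal ranges. A move of $R_b$ or $R_b^\dagger$ that ends in the range of $X_b$ starts in the range of $X_b'$, unless it is the hop that adds $b$ to the hull. The squared norms of these exceptional hops sum to at most $C\langle N\rangle$, since each occupied site has at most $q$ of them, with amplitude $q^{-1/2}$. Hence

$$
\sum_b\big(\|X_bR_b\psi\|^2+\|X_bR_b^\dagger\psi\|^2\big)\le C\langle N\rangle .
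$$

Applying Cauchy-Schwarz to $[R^\dagger,L_{\rm in}]=\sum_b[R_b^\dagger,L_b]$ gives $|\langle[R^\dagger,L_{\rm in}]\rangle|\le Cq^{-1/2}\langle N\rangle$.

*Doping.* We have $[S^\dagger,L_2]=\sum_{v,i}[a^\dagger_{vi},L_2]f_{vi}$. Each term needs $v$ to be an occupied parent, and leaves at least two quanta on it. If $v$ was a leaf, the result has grade 1 and does not contribute. So the expectation is at most $Cw\langle N'\rangle$ in modulus.

Also $[B^\dagger,L_2]=B^\dagger L_2$, which takes a site from three quanta to one. Its expectation is at most $Cw\langle N'\rangle^{1/2}\langle N\rangle^{1/2}$. Together,

$$
|\langle[R^\dagger,L_2]\rangle|\le Cw\langle N'+g^2N\rangle .
$$

Choose $c_0$ so that $Cw\le1/24$. Combining these bounds with (S4) gives ${\rm Re}\,[R^\dagger,L]\ge(g^2/24-Cq^{-1/2})N$, which proves the lemma. ∎

### Decay of the memory kernel

In this section $C$ may depend on $g$, $q$ and $\bar n$, but not on $F$. Put $\Lambda=QLQ-P$. It differs from $L$ by a finite-rank operator built from the local vectors $n,e,j,J$. Define the deformation $e^{-\theta R^\dagger}\Lambda e^{\theta R^\dagger}$ by its series,

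$$
\Lambda_\theta=\sum_{r\ge0}\frac{(-\theta)^r}{r!}\,{\rm ad}_{R^\dagger}^{\,r}\Lambda=L_F+K_\theta ,
$$

and define $L_\theta$ from $L$ in the same way.

Terms on disjoint sets commute, and $[R^\dagger,L_F]$ is a sum of bounded edge terms. A nonzero nested commutator of order $r$ therefore lives on a connected set of at most $r+2$ sites. At most $C^{r+1}r!$ of them contain a given site. So, apart from $L_F$ itself, ${\rm ad}^r_{R^\dagger}L$ is $N$-bounded by $C^{r+1}r!$. It changes $N$ by an amount between $-2r-2$ and $2$. The finite-rank terms obey the same bounds, because $\|R^r\phi\|\le C^{r+1}r!$ for local $\phi$. For small $\theta$, the series for $K_\theta$ and for $e^{\theta R}\phi$ thus converge geometrically.

To compare wave numbers, identify $\mathcal H_k$ with $\mathcal H_0$ by removing the phase $e^{ikx_{\min}}$, where $x_{\min}$ is the smallest occupied coordinate. A term of order $r$ changes $x_{\min}$ by at most $r+1$. Hence $K_\theta$ and $[R^\dagger,L]$ differ from their values at $k=0$ by operators $N$-bounded by $C|k|$.

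At $k=0$ we have $\Lambda_\theta=QL_\theta Q-P$, and the lemma gives

$$
-{\rm Re}\,\Lambda_\theta\ge\theta\,(g^2/30-C\theta)\,QNQ+P .
\tag{S5}
$$

Note that $N\le2QNQ+8P$. Fix $\theta_0$ small, and then $k_0$ small. For $|k|\le k_0$ we obtain

$$
{\rm Re}\,\Lambda_{\theta_0}\le-\gamma N,\qquad {\rm Re}\,\Lambda_\theta\le C\quad(0\le\theta\le\theta_0),
\tag{S6}
$$

with $\gamma>0$. The second bound follows from ${\rm Re}\,L_\theta=-\theta\,{\rm Re}[R^\dagger,L]+O(\theta^2)N$, since ${\rm Re}[R^\dagger,L]$ exceeds a positive multiple of $N$ up to a bounded operator.

The deformation is unbounded, so we justify it by truncation. Let $\Pi$ project on $N\le m$, with $m$ even. On its range put $A_\theta=L_F+\Pi K_\theta\Pi$ and $U_\theta(t)=e^{tA_\theta}$. We claim that for local $\phi,\phi'$ in the range of $Q$,

$$
\langle\phi,e^{tQLQ}\phi'\rangle=\lim_{m\to\infty}\langle e^{\theta R}\phi,\,U_\theta(t)\,e^{-\theta R^\dagger}\phi'\rangle,\qquad0\le\theta\le\theta_0 .
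\tag{S7}
$$

At $\theta=0$ this is the Trotter-Kato theorem, since local vectors form a core. We show that the $\theta$-derivative of the matrix element tends to zero.

The bounds on the series make $N^3K_\theta N^{-3}-K_\theta$ a bounded operator. With (S6) and Gronwall's inequality,

$$
\|N^3U_\theta(t)e^{-\theta R^\dagger}\phi'\|\le Ce^{Ct}
$$

uniformly in $m$. Since $R^\dagger$ does not raise $N$,

$$
\partial_\theta A_\theta=[A_\theta,R^\dagger]-\mathcal E,\qquad\mathcal E=\Pi R^\dagger(1-\Pi)K_\theta\Pi .
$$

The operator $\mathcal E$ acts only on $N=m$ and has norm at most $Cm^2$. Duhamel's formula gives

$$
\partial_\theta U_\theta(t)=[U_\theta(t),R^\dagger]-\int_0^tU_\theta(t-t')\,\mathcal E\,U_\theta(t')\,dt' .
$$

The commutator cancels the derivatives of the two outer exponentials in (S7). At fixed $t$ the integral contributes $O(m^2\cdot m^{-3})$. This proves (S7).

Now take $\theta=\theta_0$. By (S6), $\|U_{\theta_0}(t)\|\le e^{-2\gamma t}$, so the memory kernel decays exponentially. For ${\rm Re}\,z\ge-\gamma$ we have ${\rm Re}(z-A_{\theta_0})\ge\gamma N/2$, and hence

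$$
\|N^{1/2}(z-A_{\theta_0})^{-1}N^{1/2}\|\le2/\gamma .
$$

The vectors $e^{\theta_0R}J_a$ and $e^{-\theta_0R^\dagger}J_b$ are Lipschitz in $k$. The resolvent identity then gives $M(z,k)-M(z,0)=O(k)$. This proves part (a) of the proposition.

### Positivity of the transport coefficients

Set $k=0$. We first show that $R^\dagger j=R^\dagger J=0$.

The vector $R^\dagger j$ has grade 1 and is orthogonal to $n$, because $Rn=0$. So it vanishes.

The vector $R^\dagger J$ has grade 2. Up to normalization, $J$ and $R$ depend on the filling only through $g$, so we may take $\bar n=1$. Both are then invariant under the particle-hole map $c_v\to\pm c_v^\dagger$, with signs alternating on the tree. The invariant vectors of grade 2 are combinations of bond kinetic energies and the on-site interaction. All of these are even under the reflection that inverts the first generator. This reflection commutes with $R$ and reverses $J$, so $R^\dagger J=0$.

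Let $\phi$ be a unit vector in the span of $j$ and $J$. Write $M_\phi(z)$ for the Laplace transform of $\langle\phi,e^{tQLQ}\phi\rangle$, and put $c=g^2/16$. For small $\theta>0$, (S5) and $N\ge2$ give $-{\rm Re}\,A_\theta\ge\theta c$ on the range of $Q$.

Put $u=(i\omega-A_\theta)^{-1}\phi$. Since $e^{-\theta R^\dagger}\phi=\phi$, (S7) gives $M_\phi(i\omega)=\lim_m\langle e^{\theta R}\phi,u\rangle$. Moreover ${\rm Re}\langle\phi,u\rangle=-{\rm Re}\langle u,A_\theta u\rangle\ge\theta c\|u\|^2$. Expanding the exponential,

$$
{\rm Re}\langle e^{\theta R}\phi,u\rangle\ge\theta\Big[c\|u\|^2+{\rm Re}\langle R\phi,u\rangle-O(\theta)\|u\|\Big].
\tag{S8}
$$

Here and below, $O(\theta)$ may depend on $g$, $q$ and $\bar n$, but not on $m$ or $F$.

By (S2), $R\phi=(L-i\omega)\phi+\xi$, where $\xi=(i\omega-L_{\rm in}-L_2-L_F)\phi$. Skew-adjointness of $L$ gives

$$
\langle(L-i\omega)\phi,u\rangle=\langle\phi,(i\omega-L)u\rangle=1+O(\theta)\|u\| .
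$$

The monomials in $\phi$ have dipole moment at most $2$ in modulus and at most four quanta. Only the four-quantum part of $J$ feels $L_2$, and the explicit form of $J$ shows that this part has relative norm at most $Cg$. Also $j\perp J$. So with an absolute constant $C$,

$$
\|\xi\|\le|\omega|+2|F|+Cq^{-1/2}+Cwg .
$$

In our units $|F|\le g/8$. For $|\omega|\le g/16$, small $c_0$ and large $q$, we therefore have $\|\xi\|\le3g/8$. Minimizing (S8) over $\|u\|$ gives, for small $\theta$,

$$
{\rm Re}\,M_\phi(i\omega)\ge\theta\left[1-\frac{(3g/8+O(\theta))^2}{4c}\right]\ge\frac\theta3 .
\tag{S9}
$$

At $\omega=0$ this proves part (b).

For part (c), there is no zero with ${\rm Re}\,z>0$, because ${\rm Re}\,M_{11}\ge0$ there. A zero at $z=i\omega$ requires ${\rm Re}\,M_{11}(i\omega,0)=0$. Take $\phi=j/\|j\|$. The commutator formulas above give $\|R\phi\|^2=\langle\phi,[R^\dagger,R]\phi\rangle\le2+2g^2+C/q\le9$. Then (S8) forces

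$$
\limsup_{m\to\infty}\|u\|\le(3+O(\theta))/c .
$$

Letting $\theta\to0$ yields $|M_{11}(i\omega,0)|\le48\|j\|^2/g^2$. Since $\|j\|^2=4s^2/q$ and $\chi_e\ge2s^2$, the zero must satisfy

$$
|\omega|=F^2|M_{11}|/\chi_e\le2/q .
$$

For large $q$ this is below $g/16$, which contradicts (S9). This completes the proof of the proposition. ∎
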